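# Bulk Universality for Non-Hermitian Polynomials in Real, Complex, and Quaternionic Gaussian Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the local eigenvalue statistics in the bulk of a non-composite polynomial, not assumed self-adjoint, in several independent Gaussian matrices. For complex matrices the limit is the Ginibre point process. For real and quaternionic matrices it is again the Ginibre process if the polynomial is not isospectral to its transpose. If the polynomial equals its transpose, the limit is a process depending only on whether the matrices are real or quaternionic. The existence of these two limits is part of the result.

The proof reduces the eigenvalues near a point to the singular values and singular vectors at that point. Its main step is a Wick formula for the overlaps of the singular vectors.

## 1 Introduction

Self-adjoint random matrices fall into the classes $\beta=1,2,4$, which differ in how strongly their eigenvalues repel. Matrices which are not self-adjoint are also expected to have three kinds of bulk statistics [16]: those of the Ginibre ensemble [13], of complex symmetric matrices, and of complex self-dual matrices. The last two classes are called AI$^\dagger$ and AII$^\dagger$.

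We consider matrices built from several independent ensembles. For example, we may take
$$Z_1Z_2+Z_2Z_1\qquad\text{or}\qquad X_1^2+i\,(X_1X_2+X_2X_1),$$
where the $Z_k$ are quaternionic Ginibre matrices and the $X_k$ are Gaussian symplectic ensemble (GSE) matrices. The moments of such expressions are given exactly by the topological expansion of Redelmeier [23], but moments do not locate individual eigenvalues. We show that the first expression has Ginibre statistics, and that the second has the statistics of $X_1+iX_2$. This is an instance of a general result, Theorem 3.1.

For self-adjoint polynomials, local laws are given in [12], and Guionnet, Huang and Wang [14] have proved bulk universality in the real and complex non-composite case. Without self-adjointness, the global eigenvalue distribution was found only recently (see [9] for degree two and [8, 17] for arbitrary degree). Bulk universality is known for a single matrix with independent entries [10, 20, 22] and for integrable examples such as products [1]. We know of no earlier local limit for a general polynomial in any of the three classes.

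Several ideas are taken from earlier work. Linearization, a local law, and a weak bound on eigenvector overlaps are used together in [14]; for overlap bounds see also [6, 7]. The trace constraint in our stability estimate is from [2]. Moment bounds are derived from loop equations in [5], and Bourgade and Huang [4] characterize point processes by converting loop equations into linear equations for powers of characteristic polynomials. Zeros are identified through traces of powers in [3]. Section 7 is a rigorous version of the reduction to a sigma model used in physics [11, 21]. Replicas enter there only through polynomial identities.

Section 2 collects notation and algebraic lemmas, and Section 3 states the theorem. In Section 4 we analyse the Dyson equation, and in Section 5 we prove a local law and a weak overlap bound. In Section 6 we find the limit of the small singular values. In Section 7 we prove the Wick formula for overlaps, and in Section 8 we deduce the theorem.

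## 2 Preliminaries

**Notation 2.1.** We write $\mathrm{Tr}$ and $\mathrm{tr}$ for the trace and normalized trace, and $\|\cdot\|$ and $\|\cdot\|_2$ for the operator and unnormalized Hilbert–Schmidt norms. For $Y\in M_m\otimes M_n$ we put $\langle Y\rangle=(\mathrm{id}\otimes\mathrm{tr})Y$. We often omit tensor factors equal to $1$.

We write $A\prec B$ if $\mathbb P(\|A\|>n^\epsilon B)\le n^{-D}$ for all $\epsilon,D>0$ and large $n$. The variables whose expectations we estimate this way are bounded by powers of $n$, so such bounds pass to their moments.

### 2.1 Gaussian Matrices

**Definition 2.2.** For $\beta=1$ let $\Omega_n=1$. For $\beta=4$ let $n$ be even and let $\Omega_n$ be the standard symplectic form. In both cases put $A^t=\Omega_n^{-1}A^T\Omega_n$.

Let $Y_1,\dots,Y_d$ be independent $n\times n$ GUE matrices with entries of variance $1/n$. If $\beta=2$, let $X_a=Y_a$. Otherwise fix signs $\varepsilon_a$ and let $X_a=(Y_a+\varepsilon_aY_a^t)/\sqrt2$.

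When $\varepsilon_a=1$ this is a GOE matrix, or a GSE matrix in its complex representation. When $\varepsilon_1=1$ and $\varepsilon_2=-1$, the matrix $(X_1+iX_2)/\sqrt2$ is a real or quaternionic Ginibre matrix. Polynomials in the $X_a$ therefore include polynomials in Ginibre matrices and their adjoints.

Let $\chi=1,0,-1$ and $\kappa=\frac12,1,\frac12$ for $\beta=1,2,4$. Then
$$\mathbb E[X_aAX_a]=\mathrm{tr}A+\frac{\chi\varepsilon_a}{n}A^t,\qquad \mathbb E[X_a\mathrm{Tr}(X_aA)]=\frac{A}{\kappa n},\tag{1}$$
where the second formula assumes $A^t=\varepsilon_aA$ if $\beta\neq2$. Gaussian integration by parts gives the following.

**Lemma 2.3.** *Let $W=\sum K_a\otimes X_a$, $S(T)=\sum K_aTK_a$, $G=(\Lambda-W)^{-1}$ and $g=\langle G\rangle$, with $G$ bounded. Let $\tilde W$ be an independent copy of $W$, and let $G^\sharp=(\mathrm{id}\otimes t)G$. For smooth $F$ with $F$ and its gradient polynomially bounded,*
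$$\mathbb E\big[((\Lambda-S(g))g-1)F\big]=\frac\chi n\sum_a\varepsilon_a\mathbb E\big[\langle K_aG^\sharp K_aG\rangle F\big]+\mathbb E\big[\langle\tilde WG\rangle\,\partial_{\tilde W}F\big].$$

### 2.2 Polynomials and Pencils

**Definition 2.4.** On $\mathbb C\langle x_1,\dots,x_d\rangle$ let $*$ be the involution fixing the $x_a$, and let $t$ be the linear anti-automorphism with $x_a^t=\varepsilon_ax_a$. A nonconstant polynomial $P$ is *composite* if $P=f(Q)$ for a one-variable polynomial $f$ of degree at least two. Two polynomials are *isospectral* if their values at every tuple of complex matrices have the same characteristic polynomial.

The *Brown measure* of $P$ is $\mu_P=\frac1{2\pi}\Delta h$. Here $h(z)=\mathrm{tr}\log|z-P(s)|$, and $s$ is a free semicircular family.

**Lemma 2.5** (Volčič [24, Theorem A]; Helton, Klep, Volčič [18, Section 2]). *If $P$ is not composite, then for all but finitely many $z$, $\det(z-P(X))$ is an irreducible polynomial in the entries of the $k\times k$ matrices $X_a$ for all large $k$. If $Q\ne0$, then $\det Q(X)$ is not identically zero for all large $k$.*

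**Definition 2.6.** A *pencil* is an expression $L=\Lambda+\sum K_ax_a$ with coefficients $\Lambda,K_a\in M_m$. It is *equivalent* to $ALB$ for invertible $A,B\in M_m$. A nonzero pencil is *indecomposable* if it is not equivalent to one with a $p\times q$ zero block, where $p,q\ge1$ and $p+q=m$. The pencil $L^*$ has coefficients $\Lambda^*,K_a^*$, and $L^t$ has coefficients $\Lambda^T,\varepsilon_aK_a^T$.

**Lemma 2.7** (Schur). *Let $L,L'$ be indecomposable of the same size, and suppose $AL=L'B$. Then $A$ and $B$ are both zero or both invertible. If $L=L'$, they are the same scalar.*

*Proof.* The images of a subspace under the coefficients span a space of at least the same dimension, and of larger dimension if the subspace is proper and nonzero. Apply this to $\ker B$ and to the range of $B$. For the last claim, subtract an eigenvalue of $B$. ∎

From now on $P$ is non-composite and, after a translation, $P(0)=0$. We consider three cases:

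- **(A)** $\beta=2$;
- **(A′)** $\beta\ne2$, and $P$ and $P^t$ are not isospectral;
- **(S)** $\beta\ne2$ and $P^t=P$.

**Lemma 2.8.** *There is a pencil $L(z)=zJ+(1-J)+\sum K_ax_a$, with $J=e_{11}$, whose lower right block is unipotent and has Schur complement $z-P$. In case (S), $L^t=L$.*

*There is a set $\mathcal C$, consisting of finitely many points and at most two lines, outside which $L(z)$ is indecomposable and inequivalent to $L(z)^*$. In case (A′), the four pencils $L,L^*,L^t,L^{*t}$ are pairwise inequivalent outside $\mathcal C$.*

*Proof.* Let $P[\cdot]$ be the linear functional sending a word to its coefficient in $P$. Let $\mathcal V$ be the span of the nonempty words, modulo those $p$ such that $P[up]=0$ for every nonempty word $u$. Separating the constant term, we regard $\mathbb C\oplus\mathcal V$ as a quotient of the free algebra. Define $-K_ap=(P[x_ap],x_ap)$, and let $J$ project onto $\mathbb C$.

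The left multiplications on $\mathcal V$ are jointly nilpotent, and expanding the Schur complement gives $z-P$. Hence $\det L(z)=\det(z-P)$ on matrices of every size. In case (S), the form $P[p^tp']$ on $\mathcal V$ is symmetric and nondegenerate, and in an orthonormal basis $K_a^T=\varepsilon_aK_a$.

Let $u$ be a word of top degree in $P$. If all $K_a$ annihilate $p$, then $P[up]=0$, so $p$ has no constant term, and hence $p=0$ in $\mathcal V$. The ranges of the $K_a$ span the vectors $(P[p],p)$ with $p(0)=0$. Taking $p=u$ shows that they span everything. Thus the $K_a$ have no common null vector on either side.

Let $z\neq0$ be as in Lemma 2.5, and suppose $L(z)$ is equivalent to a block triangular pencil. One diagonal block has constant determinant on matrices of infinitely many sizes, and hence of all sizes. Normalize it to $1-\sum N_ax_a$. Then $\sum N_a\otimes X_a$ is always nilpotent, so all nonempty words in the $N_a$ have trace zero, and the $N_a$ are jointly nilpotent. This gives a common null vector of the $K_a$ on one side, a contradiction.

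An equivalence of $L$ with one of the other three pencils gives
$$\det(z-P(X))=c^k\det(z'-P'(X))$$
for all sizes $k$. Here $(z',P')$ is $(\bar z,P^*)$, $(\bar z,P^{*t})$ or $(z,P^t)$. By Lemma 2.5, the terms of top degree determine $c$ independently of $z$. Setting $X=0$ gives $z=cz'$. In the first two cases this confines $z$ to a line. In the third it gives $c=1$, and in case (A′) the identity then holds for only finitely many $z$. ∎

## 3 The Three Bulk Limits

Put $\theta=1$ in cases (A) and (A′), and $\theta=\beta/2$ in case (S). Let $z_1,\dots,z_n$ be the eigenvalues of $P(X)$, with multiplicity.

**Theorem 3.1.** *There are point processes $\mathcal X_{1/2},\mathcal X_1,\mathcal X_2$ on $\mathbb C$ with the following property. Let $P$ be non-composite, in case (A), (A′) or (S). There is an open set $\mathcal B$, on which $\mu_P$ has a positive continuous density $\rho$, such that:*

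1. *$\mathcal B$ carries all of $\mu_P$, apart from any mass on at most two lines and finitely many points;*
2. *for every fixed $z\in\mathcal B$, in distribution for the vague topology,*
$$\sum_{j=1}^n\delta_{\sqrt{\pi\rho(z)n}\,(z_j-z)}\longrightarrow\mathcal X_\theta .$$

*The process $\mathcal X_1$ is the Ginibre process, with determinantal kernel $\pi^{-1}e^{\zeta\bar\zeta'-|\zeta|^2/2-|\zeta'|^2/2}$.*

**Example 3.2.** Take $P=x_1+ix_2$ with $\varepsilon_1=\varepsilon_2=1$. For $\beta=2$ this is a multiple of a Ginibre matrix, which identifies $\mathcal X_1$ [13]. For $\beta=1$ and $\beta=4$ it is the Gaussian ensemble of class AI$^\dagger$ and AII$^\dagger$ respectively. Thus $\mathcal X_{1/2}$ and $\mathcal X_2$ are the bulk limits of these classes. In the second case every eigenvalue is double.

**Remark 3.3.** The lines cannot be omitted, since $P$ may be self-adjoint. We do not treat non-Gaussian entries, composite polynomials, or, for $\beta\ne2$, polynomials isospectral but not equal to their transposes. Nor do we compute the correlation functions of $\mathcal X_{1/2}$ and $\mathcal X_2$, or prove that the three processes differ, as the numerical results of [16] indicate.

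## 4 The Dyson Equation

In cases (A) and (S) let
$$H=\begin{pmatrix}0&L\\L^*&0\end{pmatrix},$$
and in case (A′) let $H$ be the direct sum of this pencil and its transpose. Write $H=\hat\Lambda+\sum\hat K_ax_a$, with size $\hat m$, and put $S(T)=\sum\hat K_aT\hat K_a$.

Let $E_j$, $j\in I$, be the projections onto the two or four diagonal blocks. Write $j\mapsto j'$ for $1\leftrightarrow2$, $3\leftrightarrow4$, and put $\Gamma=\sum(-1)^{j-1}E_j$. Let $\hat J$ be $J$ placed in block $(1,2)$.

For $\beta\ne2$, let $\Omega_0$ exchange the two blocks in case (S) and the two summands in case (A′). Put $T^\tau=\Omega_0T^T\Omega_0$. Then $\hat\Lambda^\tau=\hat\Lambda$ and $\hat K_a^\tau=\varepsilon_a\hat K_a$.

For $\eta>0$, the matrix $M(z,\eta)=(\mathrm{id}\otimes\mathrm{tr})(i\eta-H(s))^{-1}$ is the unique solution of
$$M^{-1}=i\eta-\hat\Lambda-S(M),\qquad \mathrm{Im}\,M<0\tag{2}$$
(see [15, 19]). Differentiating in $\hat\Lambda$ shows that $\mathcal L_MT=T-MS(T)M$ is invertible.

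Write $M=w-ib$ with $w,b$ Hermitian. Then $w$ is supported on the blocks $(j,j')$, and $b=\sum b_j$ is block diagonal. All $b_j$ have the same trace, denoted $v$. We have $M^*=-\Gamma M\Gamma$, and $M^\tau=M$ when $\beta\neq2$.

**Lemma 4.1.** *Locally uniformly in $z\notin\mathcal C$, and uniformly in $0<\eta\le1$, we have $\|M\|\le C$ and $b\ge cv$.*

*Proof.* It is enough to treat one summand. Put $\tilde b=\eta+S(b)$. The imaginary part of (2) gives $b=M\tilde bM^*$, so $O=b^{-1/2}M\tilde b^{1/2}$ is unitary. The matrices $\tilde b^{-1/2}\hat K_ab^{1/2}$ are contractions. Substituting $M=b^{1/2}O\tilde b^{-1/2}$ in (2) shows that $\tilde b^{-1/2}(i\eta-\hat\Lambda)b^{1/2}$ and $\mathrm{Tr}(MS(M))$ are bounded.

By (2), the $\eta$-derivative of $-\log\det M+\frac12\mathrm{Tr}(MS(M))$ is $\mathrm{Tr}\,b\geq 0$. Hence $|\det M|\ge c$.

Let $\xi_1\ge\dots\ge\xi_m$ and $\xi_1'\ge\dots\ge\xi_m'$ be the eigenvalues of $\tilde b_1^{-1/2}$ and $b_2^{1/2}$. The pencil $\tilde b_1^{-1/2}Lb_2^{1/2}$ has bounded coefficients. By indecomposability and compactness, $\xi_p\xi'_q\le C$ whenever $p+q\ge m$. Therefore
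$$\det(\tilde b_1^{-1/2}b_2^{1/2})=\xi_m\xi_m'\prod_{p<m}\xi_p\xi'_{m-p}\le C\xi_m\xi'_m\le C' .$$
The same holds with the blocks exchanged, and the product of the two determinants is $|\det M|$. So $\xi_m\xi'_m\ge c$.

Since $\xi_1\xi_m'$ and $\xi_m\xi_1'$ are bounded, $\tilde b_1$ and $b_2$ are comparable to one scalar, which must be $v$. The same is true of $\tilde b_2$ and $b_1$. Both claims follow. ∎

Let $\mathcal B_0$ be the set of $z\notin\mathcal C$ for which some limit point $M$ of $M(z',\eta)$, as $(z',\eta)\to(z,0)$, has $b\ne0$. By Lemma 4.1 it then has $b>0$.

**Lemma 4.2.** *For such an $M$, the kernel of $\mathcal L_M$ is contained in the span of the $b_j-b_{j'}$.*

*Proof.* Put $A_a=M\hat K_a$ and $\Phi(T)=\sum A_aTA_a^*$. The kernel consists of the matrices $T\Gamma$ with $\Phi(T)=T$. We have $b=MS(b)M^*=M^*S(b)M$. So $\Phi$ fixes $b$ and preserves the faithful functional $\mathrm{Tr}(S(b)\,\cdot)$.

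After conjugating the $A_a$ by $b^{1/2}$, the map $\Phi$ is unital. A fixed point $T$ then satisfies
$$\sum_a[A_a,T][A_a,T]^*=\Phi(TT^*)-TT^*,$$
and the invariant functional vanishes on the right side. Undoing the conjugation, every fixed point is $Cb$ with $C$ commuting with the $A_a$.

Since $M\hat\Lambda=-1-\sum A_a^2$, we get $(M^{-1}CM)H=HC$. By Lemmas 2.7 and 2.8, $C=\sum c_jE_j$ and $M^{-1}CM=\sum c_{j'}E_j$. The diagonal blocks of $M$ are nonzero, so $c_j=c_{j'}$. ∎

**Proposition 4.3.** *The set $\mathcal B_0$ is open, and $M$ extends to a locally Lipschitz function on $\mathcal B_0\times[0,\infty)$, which is $C^1$ in $z$ at $\eta=0$. On $\mathcal B_0$ the measure $\mu_P$ has a continuous density $\rho$, and*
$$\partial_z\mathrm{Tr}(\hat J^*M(z,0))=-\pi\rho(z).\tag{3}$$
*The complement of $\mathcal B_0\cup\mathcal C$ has $\mu_P$-measure zero.*

*Proof.* **Regularity.** Let $\mathcal N$ be the space of $T$ with $\mathrm{Tr}(E_jT)=\mathrm{Tr}(E_{j'}T)$ for all $j$. It contains every $M(z,\eta)$, and $\mathcal L_M$ is injective on it by Lemma 4.2. The difference $\Delta=M'-M$ of two solutions satisfies
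$$\mathcal L_M\Delta=M\big(\hat\Lambda'-\hat\Lambda-i(\eta'-\eta)\big)M'+MS(\Delta)\Delta .$$
Thus $\|\Delta\|\le C(|z'-z|+|\eta'-\eta|)$ whenever $\Delta$ is small. A half-neighbourhood of $(z,0)$ is connected, so $M(z',\eta)$ stays near the limit point throughout it. This gives openness and the Lipschitz bound. The same equation then gives continuous differentiability.

**The density.** The functions $\frac12(\mathrm{Tr}\otimes\mathrm{tr})\log(LL^*+\eta^2)$, evaluated at $s$, decrease to $h$. Their $\partial_{\bar z}$-derivatives are $-\frac12\mathrm{Tr}(\hat J^*M)$. This proves (3).

**The remaining points.** Let $z\notin\mathcal B_0\cup\mathcal C$. The block $u=M_{21}$ of any limit point satisfies $u^{-1}=-\Lambda-\sum K_auK_a$, where $\Lambda=zJ+1-J$.

Suppose there are two different such blocks $u,u'$. Then $T=u-u'$ satisfies $T=\sum A_aTA_a'^*$, with $A_a=uK_a$ and $A_a'=u'^*K_a^*$. The inequality $b\ge MS(b)M^*$, divided by $v$, passes to the limit. By Lemma 4.1 we may therefore assume, after similarities and scaling, that $\sum A_aA_a^*\le1$, $\sum A'_aA_a'^*\le1$ and $\|T\|=1$.

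If $\|T\xi\|=\|\xi\|$, equality in the Cauchy–Schwarz inequality gives
$$A_a^*T\xi=TA_a'^*\xi,\qquad \|TA_a'^*\xi\|=\|A_a'^*\xi\| .$$
These $\xi$ therefore form a nonzero subspace invariant under the $A_a'^*$. Now $L$ is equivalent to $1+\sum A_a^2-\sum A_ax_a$, and $L^*$ to the same expression in $A'$. By indecomposability the subspace is everything. Then $T$ makes $L$ and $L^*$ equivalent, a contradiction.

So $u$ is unique, and $\nabla h$ is continuous outside $\mathcal C$. The mass of a disc of radius $\epsilon$ is the flux of $\nabla h/2\pi$, which is $o(\epsilon)$ locally uniformly. Hence no smooth arc or point outside $\mathcal C$ has positive mass.

By (2), the set $\mathcal B_0$ and the function $u$ are semialgebraic. Apart from finitely many smooth arcs and points, the complement of $\mathcal B_0$ is therefore an open set on which $u$ is smooth. There,
$$d\Big(\log\det u+\mathrm{Tr}(\Lambda u)+\tfrac12\sum_a\mathrm{Tr}(uK_a)^2\Big)=\mathrm{Tr}(Ju)\,dz .$$
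Thus $\mathrm{Tr}(Ju)=-2\partial_zh$ is holomorphic, and $h$ is harmonic. ∎

We take $\mathcal B=\{z\in\mathcal B_0:\rho(z)>0\}$, which proves part 1 of the theorem. All estimates below are locally uniform in $z\in\mathcal B$. From now on $M,w,b,v$, written without arguments, denote the values at $\eta=0$.

## 5 The Local Law

Evaluate $H$ at $X$, and put $G=(i\eta-H)^{-1}$ and $g=\langle G\rangle$. Then $g\in\mathcal N$, $G^*=-\Gamma G\Gamma$, and $\|G\|_2^2=n|\mathrm{Im}\,\mathrm{Tr}\,g|/\eta$.

**Lemma 5.1.** *In Lemma 2.3 suppose $\Lambda$ is bounded and $\|G\|\le n^C$. Suppose $g\prec\gamma$, $\|G\|_2\prec nh_1$ and $G\prec nh_2$, with $\gamma\ge1$ and $h_1,h_2\geq n^{-C}$ deterministic. Then*
$$(\Lambda-S(g))g-1\prec h_1^2+h_1(\gamma h_2)^{1/2}.$$

*Proof.* Let $u$ be an entry of the left side, and take $F=u^{p-1}\bar u^p$. Averaged over $\tilde W$, the squared norms of $\langle\tilde WG\rangle$ and $\partial_{\tilde W}g$ are at most $Cn^{-3}\|G\|_2^2$ and $Cn^{-3}\|G\|^2\|G\|_2^2$. Thus
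$$\mathbb E|u|^{2p}\le n^\epsilon\big(h_1^2\,\mathbb E|u|^{2p-1}+\gamma h_1^2h_2\,\mathbb E|u|^{2p-2}\big)+n^{-D}.$$
Apply Hölder's and Markov's inequalities. ∎

**Lemma 5.2.** *For fixed $\delta>0$ and $n^{-1+\delta}\le\eta\le1$, we have $g-M(z,\eta)\prec1/(n\eta)$. For $c/n\le\eta\le1$, we have $g\prec1$.*

*Proof.* The maps $\mathcal L_{M(z,\eta)}$ are bounded below on $\mathcal N$, uniformly in $\eta\ge0$. So if $g-M(z,\eta)$ is smaller than a fixed constant, it is bounded by $C$ times the residual $(i\eta-\hat\Lambda-S(g))g-1$. This smallness holds at a large constant value of $\eta$.

The function $\eta|\mathrm{Im}\,\mathrm{Tr}\,g|$ is increasing, and $\|\partial_\eta g\|\le C|\mathrm{Im}\,\mathrm{Tr}\,g|/\eta$. Thus $g(\eta')\prec1$ implies $g(\eta)\prec\eta'/\eta$ for $\eta\le\eta'$.

Decrease $\eta$ by a factor of at most $n^{\delta/2}$. Lemma 5.1 bounds the residual by $n^{-\delta/2}$, simultaneously in $\eta$ after passing to a fine grid. By continuity $g-M(z,\eta)$ remains small. A second use of Lemma 5.1, with $\gamma=1$, gives the bound $1/(n\eta)$.

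Finitely many steps prove the first claim. The second follows because $\delta$ is arbitrary. ∎

Let $\Pi_\eta$ be the spectral projection of $H$ on $[-\eta,\eta]$. For $1/n\le\eta\le1$, the lemma gives
$$\mathrm{rank}\,\Pi_\eta\prec n\eta,\qquad \|(1-\Pi_\eta)H^{-1}\|_2^2\prec n/\eta .\tag{4}$$

Call $C\in M_{\hat m}$ *regular* if $\mathrm{Tr}(Cb_j)=0$ for all $j$. Regularity is preserved by adjoints, by $\tau$, and by multiplication by $\Gamma$.

**Proposition 5.3.** *If $C$ is regular and $\eta$ is of order $1/n$, then*
$$n^{-1}\big\||G|^{1/2}C|G|^{1/2}\big\|_2\prec n^{-1/48},\qquad \mathrm{Tr}\,C(g-w)\prec n^{-1/48}.$$

*Proof.* We first work at $\eta=n^{-2/3}$, and put $k=n\eta$. Let $\Theta$ be the maximum of
$$\eta^4\|GCG\|_2^2=\eta^2\,\mathrm{Tr}\big((\mathrm{Im}\,G)C(\mathrm{Im}\,G)C^*\big)$$
over regular $C$ of norm at most one. The right side is a combination of terms $n\eta^2\mathrm{Tr}(C''T)$, where $T=\langle GC'G\rangle$ and $C',C''$ are regular. By Lemma 4.2, such a term is at most $Cn\eta^2\|\mathcal L_MT\|$.

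Suppose $\Theta\prec q$ with $1\le q\le k$, and put $\ell=(k/q)^{1/4}$. Insert $\Pi_{\ell^2\eta}$ and its complement into the traces defining $T$. By (4),
$$\eta T\prec q^{1/2}(k\ell^2)^{1/2}/k+1/\ell=2/\ell .$$

Apply Lemma 5.1 to
$$\begin{pmatrix}i\eta-H&-\ell\eta C'\\0&i\eta-H\end{pmatrix}^{-1}=\begin{pmatrix}G&\ell\eta\,GC'G\\0&G\end{pmatrix},$$
with $\gamma=1$, $h_1=k^{-1/2}$ and $h_2=\ell/k$. The upper right block of the residual is
$$\ell\eta\big((i\eta-\hat\Lambda-S(g))T-S(T)g-C'g\big).$$
Since $g-M\prec1/k$, we obtain $\ell\eta\,\mathcal L_MT\prec\ell\eta+\ell^{1/2}/k$. Hence
$$\Theta\prec n^{-1/3}+(q/k)^{1/8}.$$
The hypothesis holds with $q=k$, and therefore also with $q=1$. So $\Theta\prec n^{-1/24}$. With $\Pi=\Pi_{n^{-2/3}}$, this gives $\|\Pi C\Pi\|_2\prec n^{-1/48}$.

Now let $\eta$ be of order $1/n$. Then $\|G\|_2\prec n$, and $\|(1-\Pi)G\|_2\prec n^{5/6}$ by (4). Splitting with $\Pi$ proves the first bound.

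For the second, let $G_1$ be the resolvent at $\eta_1=n^{-5/6}$. Lemma 5.2 gives $\mathrm{Tr}\,C(\langle G_1\rangle-w)\prec n^{-1/6}$. In $n^{-1}\mathrm{Tr}\,C(G-G_1)$, the part containing $\Pi$ is $\prec\|\Pi C\Pi\|_2$. The rest is $\prec n^{-1/6}$ by (4). ∎

## 6 Small Singular Values

Let $\omega=2$ in case (S) with $\beta=4$, and $\omega=1$ otherwise. The singular values of $L$ occur in groups of $\omega$. List one from each group as $\sigma_1\le\sigma_2\le\cdots$, and put
$$\alpha=v/\omega,\qquad\lambda_j=(\alpha n\sigma_j)^2,\qquad r(y)=\sum_j\frac1{\lambda_j+y},\qquad D_y=\sum_j\frac{\lambda_j}{\lambda_j+y}\frac{\partial}{\partial\lambda_j}.$$

A *test function* is a smooth function of finitely many integrals of $r$ against measures with compact support in $(0,\infty)$. We require it and its gradient to be polynomially bounded.

**Lemma 6.1.** *For $y>0$ and any test function $F$,*
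$$\mathbb E\Big[\big(yr(y)^2+(1-\theta^{-1})yr'(y)-1\big)F+\theta^{-1}D_yF\Big]\longrightarrow0 .\tag{5}$$

*Proof.* Take the trace in Lemma 2.3 at $\eta=\sqrt y/(\alpha n)$. We write $\approx$ for equality up to an error $\prec n^{-1/48}$. The number $\mathrm{Tr}(b_jS(b_{j'}))$ is positive and independent of $j$; denote it by $c_0v^2$.

For any $C$, the matrix $C-v^{-1}\sum\mathrm{Tr}(Cb_j)E_j$ is regular. Proposition 5.3 therefore gives $g\approx w-i\sqrt y\,r(y)\,b$. On the line $w-i\mathbb Rb$, the trace of the residual at $\eta=0$ is an even quadratic vanishing at $M$. So the factor multiplying $F$ on the left is
$$\approx|I|c_0v^2(yr^2-1).$$

If $Y$ is a function of $H$ with $|Y|\le C|G|$, the same proposition gives
$$n^{-2}\mathrm{Tr}(C_1GC_2Y)\approx(nv)^{-2}\sum_{j,k}\mathrm{Tr}(C_1b_j)\mathrm{Tr}(C_2b_k)\mathrm{Tr}(E_jGE_kY).$$
We apply this with matrix units $C_1,C_2$. For $\beta\ne2$ we have $G^\sharp=(\tau\otimes\mathrm{id})G$, so the first factor on the right of Lemma 2.3 becomes
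$$\chi(nv)^{-2}\sum_{j,k}\mathrm{Tr}(b_jS(b_k^\tau))\,\mathrm{Tr}(E_jGE_kG).$$
This vanishes in cases (A) and (A′). In case (S) we have $b_k^\tau=b_{k'}$, and it equals $2\chi c_0\omega\alpha^2yr'$.

Finally, $\partial_{\tilde W}F$ is a combination of terms $\mathrm{Tr}(\tilde WY)$ with $Y$ as above. By (1), each contributes
$$\frac{c_0}{\kappa n^2}\sum_j\mathrm{Tr}(E_jGE_{j'}Y),$$
and the total is $-2c_0\alpha^2\kappa^{-1}D_yF$.

Divide by $|I|c_0v^2$. We have $2/(\kappa|I|\omega^2)=\theta^{-1}$ in every case, and $-\chi/\omega=1-\theta^{-1}$ in case (S). This gives (5). ∎

**Proposition 6.2.** *The sequence $((1+\lambda_j)^{-1})_j$ converges in distribution in $\ell^1$. The limit depends only on $\theta$, and has $\lambda_1>0$ almost surely. For $y\ge1$ and $p\geq1$,*
$$\limsup_n\mathbb E(\sqrt y\,r(y))^p\le(Cp)^{p/2}.\tag{6}$$

*Proof.* **Tightness.** Take $F=r(y)^p$ in (5), and use $y|r'|\le r$ and $|D_yr(y)|\le r/y$. With $u=\sqrt y\,r(y)$ we get
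$$\mathbb Eu^{p+2}\le C\,\mathbb Eu^{p+1}+C(p+1)\mathbb Eu^p+o(1),$$
which gives (6).

There are at most $2yr(y)$ points $\lambda_j\le y$, and the others contribute at most $2r(y)$ to the $\ell^1$ norm. So the sequence is tight, and every limit satisfies (5) with equality. We now work with such a limit.

**The endpoints.** Let $k$ be the number of $\lambda_j$ equal to zero. Take $F=1$, multiply by $y$, and let $y\to0$. This gives $\mathbb E[k^2-(1-\theta^{-1})k]=0$, so $k=0$.

Next take $y=1$ and $F=e^{-Kr(1)}$, and let $K\to\infty$. This gives $\mathbb P(r\equiv0)=0$. Both limits are justified by dominated convergence.

**Uniqueness.** Define
$$Q(y)=\prod_j(1+y/\lambda_j)^{-\theta},\qquad U(y_1,\dots,y_q)=\mathbb E\prod_{k=1}^qQ(y_k).$$
The function $U$ is symmetric and continuous on $[0,\infty)^q$, smooth in the interior, and tends to zero at infinity.

Apply (5) at $y=y_1$ to $F=\exp(-\theta\sum_k\int_\epsilon^{y_k}r)$, and let $\epsilon\to0$. The quantities $|D_yF|$ are dominated by $\theta q\,r(y)$, and in the limit
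$$D_yF=-\theta F\sum_ky_k\frac{r(y)-r(y_k)}{y-y_k}.$$
Since $\partial_kF=-\theta r(y_k)F$, we obtain
$$\frac{y_1}\theta\,\partial_1^2U+\sum_{k\ne1}y_k\frac{(\partial_1-\partial_k)U}{y_1-y_k}=\theta U .$$
Where $y_k=y_1$, symmetry shows that the quotient is $\frac12(\partial_1-\partial_k)^2U$.

Take the difference of the functions $U$ for two limits with the same $\theta$. By induction on $q$, it vanishes on the boundary. At a positive interior maximum, the left side of the equation would be nonpositive and the right side positive. A negative minimum is excluded in the same way, so the difference is zero.

The variables $Q(y)$ are bounded, so their moments determine their joint law. This determines the law of the $\lambda_j$. ∎

## 7 A Wick Formula for Overlaps

Fix $\eta=1/(\alpha n)$. On the first two blocks put
$$\mathsf G=G/(\alpha n),\qquad \mathsf A=\alpha\big(n/(\pi\rho)\big)^{1/2}\hat J .$$
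Let $Z_0$ be an $mn\times mn$ matrix of independent standard complex Gaussians, independent of $X$. Let $\tilde{\mathsf A}$ have one nonzero block, in position $(1,2)$. This block is $Z_0$ in cases (A) and (A′), and $\omega^{-1}(Z_0+Z_0^{T\otimes t})/\sqrt2$ in case (S).

A *cycle* is a trace $\mathrm{Tr}(C_1\mathsf G\cdots C_p\mathsf G)$ with each $C_k\in\{E_1,E_2,\mathsf A,\mathsf A^*\}$. It is *admissible* unless it is $\mathrm{Tr}(\mathsf{AG})^p$ or $\mathrm{Tr}(\mathsf A^*\mathsf G)^p$ with $p\le2$.

**Proposition 7.1.** *The expectation of any product of admissible cycles is bounded, and changes by $o(1)$ when $\mathsf A$ is replaced by $\tilde{\mathsf A}$.*

### 7.1 Replicas

Let $\phi=(\phi_k)_{k\in\pm[\nu]}$, where each $\phi_k$ is a column of $\hat mn$ commuting indeterminates. If $\beta=2$, let $\phi^\dagger$ be a row of further indeterminates.

If $\beta\ne2$, let $\Omega_\nu$ be the form pairing $k$ with $-k$, symmetric for $\beta=1$ and antisymmetric for $\beta=4$. Then $\Omega=\Omega_0\otimes\Omega_\nu\otimes\Omega_n$ is symmetric. Put $\phi^\dagger=\phi^T\Omega$, and extend $\tau$ to be the transpose with respect to $\Omega$.

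Let $\mathbb W$ be the linear functional on polynomials given by Wick's formula with $\mathbb W(\phi_k\phi_l^\dagger)=\delta_{kl}G$. (For $\beta=2$, the only pairings are between $\phi$ and $\phi^\dagger$.) Put
$$\mathbf g=\langle\phi\phi^\dagger\rangle,\qquad\mathbf D=(-\hat\Lambda-S(\mathbf g))\mathbf g-1 .$$
We regard these as $\hat m\times\hat m$ matrices whose entries are $2\nu\times2\nu$ matrices. The trace over the first factor alone is $\mathrm{Tr}_0$.

**Definition 7.2.** An *observable* is a linear combination of monomials in the scalar entries of $\mathbf g$. Their replica indices have the form $\pm k$, where each $k$ is either fixed or summed over $[\nu]$.

Sorting the summed indices by their coincidences shows that $\mathbb E\mathbb W(f)$ is a polynomial in $\nu$, for large $\nu$. We write $[f]$ for its value at $\nu=0$.

By interpolation, $[f]$ is a fixed linear combination of finitely many values with $\nu$ large. So bounds for each fixed $\nu$ also bound $[f]$. If no index is summed, $[f]=\mathbb E\mathbb W(f)$.

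Define $\nabla f$ by $df=\mathrm{Tr}(\nabla f\,d\mathbf g)$, taking it $\tau$-symmetric when $\beta\ne2$.

**Lemma 7.3.** *For every observable $f$,*
$$[(\mathbf D+i\eta\mathbf g)f]=\frac1{\kappa n}[(\nabla f)\mathbf g].\tag{7}$$
*This holds entrywise, and remains true when indices of the entry, possibly shared with $f$, are summed.*

*Proof.* We use two identities for $\mathbb W$:
$$\mathbb W\big((\langle(i\eta-H)\phi\phi^\dagger\rangle-1)f\big)=\frac1{\kappa n}\mathbb W((\nabla f)\mathbf g),$$
$$\partial_V\mathbb W(F)=\kappa\,\mathbb W\big((\phi^\dagger V\phi-2\nu\,\mathrm{Tr}\,VG)F\big).$$
Here $V$ is a variation of $H$. These are the usual identities for Gaussian integrals. Being algebraic, they hold for any invertible covariance.

Integrate the $X_a$ in the first identity by parts, using the second. We have $\phi^\dagger(\hat K_a\otimes\tilde X_a)\phi=\mathrm{Tr}(\tilde X_a\Xi_a)$, where $\Xi_a$ is the partial trace of $\hat K_a\phi\phi^\dagger$ onto $M_n$. If $\beta\neq2$, then $\Xi_a^t=\varepsilon_a\Xi_a$. By (1), this term contributes
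$$n^{-1}\sum_a\langle(\hat K_a\otimes\Xi_a)\phi\phi^\dagger\rangle=S(\mathbf g)\mathbf g .$$
The other term is $\nu$ times a polynomial in $\nu$, so it vanishes at $\nu=0$. ∎

### 7.2 Orders of Observables

Treat the $\hat m^2$ entries of $\mathbf g$ as noncommuting variables, and define
$$\mathbf U_j=\frac iv\mathrm{Tr}_0(E_j\mathbf g),\qquad\mathbf h=\mathbf g-w+i\sum_jb_j\mathbf U_j,\qquad\mathbf e_j=\mathbf U_j\mathbf U_{j'}-1 .$$
Let $\mathcal I$ be the two-sided ideal generated by the $\mathbf e_j$ and the entries of $\mathbf h$. Each entry of $\mathbf h$ is $\mathrm{Tr}_0\,C(\mathbf g-w)$ for a regular $C$.

An observable has *order* $p$ if it can be written with at least $p$ factors in each term that are scalar entries of these generators. Differentiation lowers the order by at most one.

**Lemma 7.4.** *Let $(\mathbf D)$ be the ideal generated by the entries of $\mathbf D$. Then $\mathcal I\subseteq(\mathbf D)+\mathcal I^2$, and each $\mathbf e_j$ lies in $(\mathbf D)+(\mathbf h)$.*

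*Proof.* If we set $\mathbf h=0$, block $(j,j)$ of $\mathbf D$ is $S(b_{j'})b_j\mathbf e_{j'}$. Its coefficient has nonzero trace, which proves the second claim.

For the first, work modulo $\mathcal I^2$, where the $\mathbf U_j$ are invertible. Let $\mathbf a_j=\mathbf U_j$ for odd $j$ and $\mathbf a_j=1$ for even $j$. Put
$$\mathbf a=\sum E_j\mathbf a_j,\qquad\mathbf a'=\sum E_j\mathbf a_{j'},\qquad \mathbf g=\mathbf a(M+\boldsymbol\Delta)\mathbf a'^{-1}.$$
The entries of $\boldsymbol\Delta$ generate $\mathcal I$ modulo $\mathcal I^2$, and $\mathrm{Tr}_0(E_j\boldsymbol\Delta)=0$ for odd $j$.

Every coefficient $K$ of $H$ satisfies $K\mathbf a=\mathbf a'K$ and $K\mathbf a'=\mathbf aK$. Hence
$$\mathbf a'^{-1}\mathbf D\mathbf a'=M^{-1}\mathcal L_M\boldsymbol\Delta\pmod{\mathcal I^2}.\tag{8}$$
By Lemma 4.2, $\mathcal L_M$ is injective under these trace constraints. So we may solve for $\boldsymbol\Delta$. ∎

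**Lemma 7.5.** *If $f$ has order $p$, then $[f]=O(n^{-p/2+\epsilon})$ for every $\epsilon>0$.*

*Proof.* We first prove the bound with $p/48$ in place of $p/2$.

Suppose the $p$ distinguished factors are entries of $\mathbf h$. Wick's formula gives a sum of products of traces
$$n^{-l}\mathrm{Tr}(C_1G\cdots C_lG),$$
possibly with some $C_k$ replaced by $C_k^\tau$. For $l\ge2$, this trace is at most $\prod_kn^{-1}\||G|^{1/2}C_k|G|^{1/2}\|_2$. Each factor is $\prec1$, and is $\prec n^{-1/48}$ if $C_k$ is regular. A distinguished factor paired with itself combines with its constant term to give $\mathrm{Tr}\,C(g-w)$. The bound follows from Proposition 5.3.

If some distinguished factors come from the $\mathbf e_j$, induct on their number, using the second claim of Lemma 7.4. One such factor is replaced by an entry of $\mathbf h$ or of $\mathbf D$. In the latter case, (7) gains $1/n$ and removes at most one further distinguished factor.

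Now let $a_p$ be the supremum of the exponents $a$ such that $[f]=O(n^{-a})$ for all $f$ of order $p$, with $a_{-1}=a_0$. This sequence is nondecreasing and nonnegative, and we have shown that it tends to infinity. The first claim of Lemma 7.4, with (7), gives
$$a_p\ge\min(1+a_{p-2},\,a_{p+1})\qquad(p\ge1).$$
Iterating in the second argument gives $a_p\ge1+a_{p-2}$. Thus $a_p\ge p/2$. ∎

### 7.3 Proof of Proposition 7.1

**Encoding the cycles.** A product of cycles equals
$$\mathbb W\prod_{k=1}^q\frac{\phi_k^\dagger C_k\phi_{\varpi(k)}}{\alpha n}$$
for a permutation $\varpi$ of $[q]$. All the replica indices are positive, so exactly one Wick pairing contributes.

A factor with $C_k=E_j$ is a multiple of an entry of $\mathbf U_j$. Put
$$\mathbf x=\mathrm{Tr}_0\hat J(\mathbf g-w),\qquad\mathbf x'=\mathrm{Tr}_0\hat J^*(\mathbf g-w).$$
Both lie in $\mathcal I$. By admissibility, a factor with $C_k=\mathsf A$ or $\mathsf A^*$ has $\varpi(k)\ne k$. It therefore equals $(n/\pi\rho)^{1/2}$ times $\mathrm{Tr}(Y\mathbf x)$ or $\mathrm{Tr}(Y\mathbf x')$, where $Y=e_{k,\varpi(k)}$.

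**Contraction.** Let $\dot M$ be the first summand of $\partial_zM$, and put $B=M^{-1}\dot M$. Differentiating (2) gives $M^{-1}\dot MM^{-1}-S(\dot M)=\hat J$. Therefore
$$\mathrm{Tr}(BM^{-1}\mathcal L_MT)=\mathrm{Tr}(\hat JT)$$
for all $T$. Since $\mathbf x=\mathrm{Tr}_0(\hat J\boldsymbol\Delta)$ modulo $\mathcal I^2$, equation (8) gives, up to an observable of order two,
$$\mathrm{Tr}(Y\mathbf x)=\mathrm{Tr}(\mathbf{BD}),\qquad\mathbf B=\mathbf a'(B\otimes Y)\mathbf a'^{-1}.$$
Here the inverse is represented by a polynomial. If $f$ has order $p-1$, Lemmas 7.3 and 7.5 now give
$$[\mathrm{Tr}(Y\mathbf x)f]=\frac1{\kappa n}\big[\mathrm{Tr}((\nabla f)\mathbf{gB})\big]+O(n^{-(p+1)/2+\epsilon}).\tag{9}$$
The error includes the term with $\eta$ and the terms in which $\mathbf B$ is differentiated.

Up to order one, $\mathbf{gB}=\mathbf a(\dot M\otimes Y)\mathbf a'^{-1}$. Its blocks $(2,1)$ and $(1,2)$ are
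$$\dot M_{21}\otimes Y\qquad\text{and}\qquad\dot M_{12}\otimes\mathbf U_1Y\mathbf U_2 .$$
Write $\tilde Y^\circ=\tilde Y+\tilde Y^\tau$ in case (S), and $\tilde Y^\circ=\tilde Y$ otherwise. (In case (A′), the transposed part of a gradient lies in the second summand and contributes nothing.)

Apply (9) to the encoded product, with $p$ the number of factors $\mathsf A$ and $\mathsf A^*$. Derivatives of the $\mathbf U_j$ are negligible. Differentiating another factor $\mathsf A$, with matrix unit $\tilde Y$, gives a multiple of $\mathrm{Tr}(\tilde Y^\circ Y)$. This vanishes by admissibility. By (3), differentiating a factor $\mathsf A^*$ replaces the two normalized factors by
$$-\mathrm{Tr}(\tilde Y^\circ\mathbf U_1Y\mathbf U_2).\tag{10}$$
The argument is the same with $\mathsf A$ and $\mathsf A^*$ exchanged. By induction on $p$, the expectation is, up to $o(1)$, the sum over pairings of the factors $\mathsf A$ with the factors $\mathsf A^*$, each pair being replaced by (10).

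**Comparison.** For fixed $\phi$, the factors containing $\tilde{\mathsf A}$ are Gaussian in $Z_0$. Two factors $\tilde{\mathsf A}$ have covariance zero. A factor $\tilde{\mathsf A}$ and a factor $\tilde{\mathsf A}^*$ have covariance
$$(\alpha\omega)^{-2}\,\mathrm{Tr}\big(\tilde Y^\circ\,\mathrm{Tr}_0(E_1\mathbf g)\,Y\,\mathrm{Tr}_0(E_2\mathbf g)\big).$$
Since $\alpha\omega=v$, this is (10). So the same sum over pairings is exact for $\tilde{\mathsf A}$.

This sum has no summed replica indices. Its value under $\mathbb W$ is a polynomial in cycles formed from $E_1$ and $E_2$ alone. These are bounded by powers of $1+r(1)$, and (6) completes the proof. ∎

## 8 Eigenvalues

Put $\zeta_j=\sqrt{\pi\rho n}\,(z_j-z)$. On the first two blocks, let $\mathsf G_0=-(\alpha nH)^{-1}$. Differentiating $\log\det L(z)$ gives
$$T_p:=\sum_j\zeta_j^{-p}=\mathrm{Tr}(\mathsf G_0\mathsf A)^p .$$

**Lemma 8.1.** *The sequence $(T_p)_{p\ge3}$ converges in distribution to a limit depending only on $\theta$.*

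*Proof.* **A determinate family.** Put $\mathsf Y=\mathsf G^*\mathsf A\mathsf G$. Let $\mathcal T$ be the family of traces of words of length at least two in $\mathsf G,\mathsf G^*,\mathsf Y,\mathsf Y^*$. Since $\mathsf G^*=-\Gamma\mathsf G\Gamma$, they are combinations of admissible cycles. Each is bounded by a power of
$$R=\|\mathsf G\|_2^2+\|\mathsf Y\|_2^2,$$
which itself lies in the span of $\mathcal T$.

First replace $\mathsf A$ by $\tilde{\mathsf A}$, and diagonalize $L$ by its singular value decomposition. In case (S), use the Takagi or Youla form $L=U\Sigma U^{T\otimes t}$. The law of $\tilde{\mathsf A}$ is unchanged, so $\mathcal T$ becomes a fixed function of the $\lambda_j$ and an independent Gaussian array. By Proposition 6.2, we may couple so that $\mathsf G$ converges in Hilbert–Schmidt norm. Then so does $\mathsf Y$, in probability. Thus this version of $\mathcal T$ has a limit depending only on $\theta$.

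Conditionally on $X$, the $k$th moment of $\|\mathsf Y\|_2^2$ is at most $(Ck)^k\|\mathsf G\|_2^{4k}$. By (6), the limit satisfies $\mathbb ER^k\le(Ck)^{2k}$.

By Proposition 7.1, any subsequential limit of the original family has the same mixed moments. Weight both laws by $|f|^2$, where $f$ is a polynomial in $\mathcal T$. Carleman's criterion on $[0,\infty)$ shows that $R$ has the same distribution under the two weighted measures. By polarization, the two laws have the same moments on each event $\{R\le R_0\}$. All the variables are bounded there, so the laws agree.

It remains to approximate $T_p$ in probability by elements of the span of $\mathcal T$, with coefficients independent of $n$ and of the model.

**Removing the singularity.** We have
$$\mathsf G_0=f_0+\mathsf Gf_1\mathsf G,\qquad f_0=\mathsf G+i\mathsf G^2,\qquad f_1=-\mathsf G_0 .$$
Expand $T_p$ accordingly. Every term containing $f_1$ is the trace of an alternating product of $f_1$ and matrices $\mathsf{GA}(f_0\mathsf A)^k\mathsf G$. The Hilbert–Schmidt norms of the latter are tight, by Proposition 7.1.

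By Proposition 6.2, the event $\lambda_1\ge\delta$ has probability close to one for small $\delta$. On this event $\|f_1\|_2\le C_\delta\|\mathsf G\|_2$. The Stone–Weierstrass theorem also gives a polynomial $f_2$ in $\mathsf G,\mathsf G^*$ with $\|f_1-f_2\|_2\le\epsilon\|\mathsf G\|_2$ there. Hence $T_p$ is approximated by $\mathrm{Tr}(f\mathsf A)^p$, where $f=f_0+\mathsf Gf_2\mathsf G$.

**Removing the tail.** Let $f^{(k)}=f\,(1-(1-\mathsf G^*\mathsf G)^k)$. It is divisible by $\mathsf G^*\mathsf G$, so $\mathrm{Tr}(f^{(k)}\mathsf A)^p$ lies in the span of $\mathcal T$. Moreover $\|f-f^{(k)}\|_2^2\le C_f\,r(k)$.

Since $p\ge3$, all cycles involved are admissible. By Proposition 7.1, we may compute
$$\mathbb E\big|\mathrm{Tr}(f\mathsf A)^p-\mathrm{Tr}(f^{(k)}\mathsf A)^p\big|^2$$
with $\tilde{\mathsf A}$, up to $o(1)$. The difference is then a homogeneous holomorphic polynomial in the entries of $Z_0$. Its conditional second moment is at most $C_p\|f-f^{(k)}\|_2^2\|f\|_2^{2p-2}$. By (6), the limit superior of its expectation tends to zero as $k\to\infty$. ∎

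**Lemma 8.2.** *The number of $\zeta_j$ in any fixed disc is tight. The sum $\sum_{|\zeta_j|>R}|\zeta_j|^{-3}$ tends to zero in probability as $n\to\infty$ and then $R\to\infty$. The variable $\max_j|\zeta_j|^{-1}$ is tight.*

*Proof.* Let $u(\zeta)=\frac12\log\det(LL^*+n^{-2})$, with $L$ evaluated at $z+\zeta/\sqrt{\pi\rho n}$. Then
$$\Delta u=\frac{2}{\pi\rho n^3}\,\mathrm{Tr}\big(J(LL^*+n^{-2})^{-1}J(L^*L+n^{-2})^{-1}\big)\ge0 .$$
This is at most a constant times $|\mathrm{Tr}(\mathsf A^*\mathsf{GAG})|$ at the same point. Proposition 7.1 is locally uniform, so $\mathbb E\Delta u\le C$ for $|\zeta|\le c\sqrt n$.

Let $\bar u(R)$ be the mean of $u$ on the circle $|\zeta|=R$. Jensen's formula gives
$$\#\{|\zeta_j|\le R\}\,\log2\le\big(\bar u(2R)-u(0)\big)+\frac\omega2\sum_j\log(1+\alpha^2/\lambda_j).$$
The first term is nonnegative, and has expectation at most $CR^2$ when $2R\le c\sqrt n$. The second is tight by Proposition 6.2, and does not depend on $R$.

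This proves the first claim, and summing over dyadic annuli proves the second. The points at distance of order $\sqrt n$ or more contribute only $O(n^{-1/2})$.

Finally, suppose the unit disc contains at most $k$ points, and that $T_3,\dots,T_{k+2}$ and $\sum_{|\zeta_j|>1}|\zeta_j|^{-3}$ are bounded. If $\max|\zeta_j|^{-1}$ could be arbitrarily large, we could divide by it and pass to a limit. This would give at most $k$ numbers, not all zero, whose power sums of degrees $3,\dots,k+2$ vanish. The Vandermonde determinant excludes this. Since the $T_p$ are tight, the third claim follows. ∎

*Proof of Theorem 3.1.* Part 1 was proved in Section 4. By Lemma 8.2, the processes $\sum\delta_{\zeta_j}$ are tight. Along any convergent subsequence, the $T_p$ with $p\ge3$ converge jointly to the corresponding absolutely convergent sums for the limit, which has no point at zero.

These sums are the Taylor coefficients at zero of the meromorphic function
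$$\zeta\mapsto\sum_j\frac1{\zeta_j^2(\zeta_j-\zeta)}.$$
Its poles and residues determine the configuration, with multiplicities. By Lemma 8.1, the law of the limit therefore depends only on $\theta$. We call it $\mathcal X_\theta$. Example 3.2 identifies $\mathcal X_1$ as the Ginibre process. ∎
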